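\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[left=2.2cm,right=2.2cm,top=3cm,bottom=3.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\alph{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathbb{I}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
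\newcommand{\dd}{\,{\rm d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\name}[1]{\textsc{#1}}
\renewcommand{\rho}{\varrho}

\begin{document}

\title{Convex Integration for the Isothermal and Nearly Isothermal Navier--Stokes Equations and Non-Uniqueness of Finite Energy Weak Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the unforced compressible Navier--Stokes equations on the three-dimensional torus, with arbitrary constant viscosities and pressure $p=\rho^\gamma$, $1\le\gamma<\frac{21}{20}$. We prove that a dense set of initial data admits infinitely many global renormalized weak solutions. These solutions satisfy the energy equality at all times, and their velocities are continuous in time with values in $H^1$.

In the same range of exponents, the compactness theorem behind the Lions--Feireisl theory is false: limits of solutions with bounded energy need not be solutions. Moreover, every smooth initial datum without vacuum has global weak solutions in the energy class. The latter satisfy the energy equality after an arbitrarily short initial time interval.

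The results follow from a convex integration scheme in which stress is carried by dense, fast droplets of small mass.
\end{abstract}

\noindent\textbf{Keywords:} Compressible Navier--Stokes Equations, Isothermal Flow, Convex Integration, Finite Energy Weak Solutions, Non-Uniqueness, Concentration

\medskip
\noindent\textbf{MSC (2020) codes:} 35Q30 (primary), 35A02, 35D30, 76N10 (secondary)

\tableofcontents

\section{Introduction}

\subsection{The Barotropic Navier--Stokes System with Small Adiabatic Exponent}

The density $\rho\ge0$ and the velocity $u$ of a viscous barotropic gas obey
\begin{align}
\partial_t\rho+\Div(\rho u)&=0, \label{eq:mass}\\
\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla p(\rho)&=\Div\mS(\nabla u). \label{eq:mom}
\end{align}
We take $t\in[0,\infty)$, $x\in\T^3=\R^3/\Z^3$, and
$$
p(\rho)=\rho^\gamma,\qquad \mS(\nabla u)=2\mu\Big(Du-\tfrac13\Div u\,\id\Big)+\nu\Div u\,\id .
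$$
Here $Du$ is the symmetric part of $\nabla u$, and $\gamma\ge1$, $\mu>0$, $\nu\ge0$ are constants. The gas is \emph{isothermal} if $\gamma=1$. Integrals without a domain are taken over $\T^3$. The energy and the dissipation rate are
$$
E(\rho,u)=\int\Big(\tfrac12\rho|u|^2+P(\rho)\Big)\dd x,\qquad \sD(u)=\int\mS(\nabla u):\nabla u\dd x\ \ge\ \mu\|\nabla u\|_{L^2}^2,
$$
where $P(\rho)=\frac{\rho^\gamma}{\gamma-1}$ for $\gamma>1$ and $P(\rho)=\rho\log\rho-\rho+1$ for $\gamma=1$.

\subsubsection{Finite Energy Weak Solutions}

We use the standard notion of solution.

\begin{defn}\label{defn:weak}
Let $\rho_0\ge0$ and $E(\rho_0,u_0)<\infty$. A pair $(\rho,u)$ with
$$
\rho\ge0,\qquad E(\rho,u)\in L^\infty(0,\infty),\qquad u\in L^2_{\rm loc}([0,\infty);H^1),\qquad \sD(u)\in L^1(0,\infty)
$$
is a \emph{weak solution} with initial datum $(\rho_0,u_0)$ if the following holds.
\begin{enumerate}
\item For $\Theta(z)=z$ and for all $\Theta\in C^1([0,\infty))$ with compactly supported derivative,
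\begin{equation}\label{eq:renorm}
\partial_t\Theta(\rho)+\Div(\Theta(\rho)u)+\big(\rho\Theta'(\rho)-\Theta(\rho)\big)\Div u=0
\end{equation}
in the sense of distributions, with initial value $\Theta(\rho_0)$.
\item Equation \eqref{eq:mom} holds in the sense of distributions, with initial momentum $\rho_0u_0$.
\end{enumerate}
It is a \emph{finite energy weak solution} if, in addition,
\begin{equation}\label{eq:energy}
H[\rho,u](t):=E(\rho(t),u(t))+\int_0^t\sD(u)\dd t'\ \le\ E(\rho_0,u_0)\qquad\text{for a.e. }t>0.
\end{equation}
\end{defn}

All solutions constructed below belong to the smaller class
$$
\sX:=\Big\{(\rho,u)\,\Big|\,0\le\rho\in C([0,\infty);L^{4/3}),\ u\in C([0,\infty);H^1),\ \rho u\otimes u\in C([0,\infty);L^1)\Big\},
$$
in which we measure distances by
$$
d\big((\rho,u),(\rho',u')\big):=\sup_{t\ge0}\Big(\|\rho(t)-\rho'(t)\|_{L^{4/3}}+\|u(t)-u'(t)\|_{H^1}\Big).
$$

\subsubsection{Uniqueness}

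\name{Lions} \cite{Lions} constructed finite energy weak solutions for $\gamma\ge\frac95$, and \name{Feireisl}-\name{Novotn\'y}-\name{Petzeltov\'a} \cite{FNP} did so for $\gamma>\frac32$. Such solutions have the weak-strong uniqueness property \cite{FJN}. Whether they are determined by their data in general is the compressible counterpart of the uniqueness problem for Leray solutions.

For incompressible fluids, non-uniqueness was shown by \name{Buckmaster}-\name{Vicol} \cite{BV} outside the energy class, and by \name{Albritton}-\name{Bru\'e}-\name{Colombo} \cite{ABC} for Leray solutions with a force. A computer-assisted proof without force was announced by \name{Hou}-\name{Wang}-\name{Yang} \cite{HWY}. For compressible fluids, convex integration yields non-uniqueness in the inviscid case, see \name{De~Lellis}-\name{Sz\'ekelyhidi} \cite{DS10} and, for a dense set of data, \name{Boutros}-\name{Markfelder} \cite{BM}. Closest to our setting is the work of \name{Li}-\name{Qu}-\name{Zeng}-\name{Zhang} \cite{LQZZ}, who obtain non-unique weak solutions when the Laplacian is replaced by a weaker, fractional dissipation.

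We keep the full Newtonian stress and work in the class of Defn.~\ref{defn:weak}.

\begin{defn}
An initial datum is \emph{wild} if it has infinitely many weak solutions in $\sX$ for which \eqref{eq:energy} is an equality for every $t\ge0$.
\end{defn}

Our main result reads as follows.

\begin{thm}\label{thm:wild}
Let $1\le\gamma<\frac{21}{20}$, $\mu>0$ and $\nu\ge0$.
\begin{enumerate}
\item The wild data are dense in $\{\rho_0\in L^{4/3}\,|\,\rho_0\ge0\}\times H^1$. The corresponding pairs $(\rho_0,\rho_0u_0)$ are dense in $\{\rho_0\in L^\gamma\,|\,\rho_0\ge0\}\times L^{2\gamma/(\gamma+1)}$.
\item Suppose that $(\rho_0,u_0)$ has a global smooth solution with positive density, as is the case for a constant state with $\rho_0>0$. Then there are wild data $(\rho_0^k,u_0^k)\to(\rho_0,u_0)$ in $L^{4/3}\times H^1$ with $\sqrt{\rho_0^k}\,u_0^k\to\sqrt{\rho_0}\,u_0$ in $L^2$.
\end{enumerate}
\end{thm}

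\subsubsection{Existence and Compactness}

The existence results of \cite{Lions,FNP} rest on the following stability property. We quote it only for comparison.

\begin{thm}[\name{Lions} \cite{Lions}, \name{Feireisl} \cite{Fei}]\label{thm:LF}
Let $\gamma>\frac32$. Consider finite energy weak solutions whose initial energies are bounded and whose initial densities converge in $L^1$. Then a subsequence converges weakly to a weak solution.
\end{thm}

For small $\gamma$ the energy estimate does not prevent $\rho u\otimes u$ from concentrating. It is a long-standing problem whether such concentrations occur and affect the limit equation. Global solutions for small $\gamma$ are known near equilibrium \cite{MN,Hoff} and under symmetry assumptions \cite{JZ}. In two dimensions, \name{Plotnikov}-\name{Weigant} \cite{PW} treated even $\gamma=1$. In three dimensions, \name{Hu} \cite{Hu} estimated the size of the possible concentration set, and \name{Abbatiello}-\name{Feireisl}-\name{Novotn\'y} \cite{AFN} built the defect into a generalized notion of solution.

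We show that near $\gamma=1$ the defect really occurs, and that it can balance an arbitrary smooth force of zero mean. By a \emph{smooth flow} on a time interval we mean a smooth pair $(\rho,u)$ with $\rho>0$ which solves \eqref{eq:mass} and has constant total momentum $\int\rho u\dd x$. It need not solve \eqref{eq:mom}.

\begin{thm}\label{thm:compact}
Let $1\le\gamma<\frac{21}{20}$. Let $(\ov\rho,\ov u)$ be a smooth flow on $[0,\infty)$ which for large $t$ is independent of $t$ and satisfies $\nabla\ov u=0$. Then there are finite energy weak solutions $(\rho_k,u_k)\in\sX$, all with the same initial energy, such that $d\big((\rho_k,u_k),(\ov\rho,\ov u)\big)\to0$.

In particular, Thm.~\ref{thm:LF} is false for these $\gamma$: one may take $\ov u=0$ and any smooth, positive, non-constant $\ov\rho=\ov\rho(x)$.
\end{thm}

The same mechanism produces global solutions for prescribed large data.

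\begin{thm}\label{thm:exist}
Let $1\le\gamma<\frac{21}{20}$, let $(\rho_0,u_0)$ be smooth with $\rho_0>0$, and let $t_0>0$. Then there are infinitely many weak solutions $(\rho,u)\in\sX$ with this initial datum such that $H[\rho,u]$ is constant on $[t_0,\infty)$.
\end{thm}

\begin{rem}
These results have three limitations.
\begin{itemize}
\item In Thm.~\ref{thm:exist} the function $H$ increases on $[0,t_0]$. We do \emph{not} prove that every datum has a solution satisfying \eqref{eq:energy}. We obtain this for the dense set of Thm.~\ref{thm:wild}.
\item The topologies in Thm.~\ref{thm:wild}\,(a) do not control the kinetic energy. Convergence of the energies is claimed only in part (b).
\item We do not claim that the exponent $\frac{21}{20}$ is optimal.
\end{itemize}
\end{rem}

\subsection{The Convex Integration Scheme}

\subsubsection{Droplets}

A droplet of mass $M$, radius $r$ and speed $V$ has kinetic energy of order $MV^2$ and dissipates at a rate of order $rV^2$. If $M\sim V^{-2}$ and $r\ll M$, it carries momentum flux of order one with negligible mass and dissipation. By steering it along a suitable path, we prescribe the time average of this flux.

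The difficulty is that such fluxes are positive semi-definite, and there is no free pressure which could absorb a trace. Hence the next step of the iteration cannot cancel an arbitrary stress that is small in $L^1$. We therefore measure errors by a one-sided functional $\sN$, which is dual to the monotone vector fields.

In this sense the pressure of the droplet is a large error, of size $F\approx V^{4(\gamma-1)}$. We pass this force on to the surrounding gas at a distance $s\ll F^{-1}$, at a cost of $Fs$. Because the droplet is fast and sweeps the whole torus, the inertia of the gas absorbs the force. Our estimates for this require $F^5\ll V$, that is, $\gamma<\frac{21}{20}$.

\subsubsection{Related Techniques}

Subsolutions and prescribed energy profiles go back to \cite{DS09,DS10}. Concentrated densities were introduced for the transport equation by \name{Modena}-\name{Sz\'ekelyhidi} \cite{MSz}, and fast moving ones by \name{Modena}-\name{Sattig} \cite{MSa}. The idea of cancelling an error by the time average of a single moving blob is due to \name{Bru\'e}-\name{Colombo}-\name{Kumar} \cite{BCK}. Temporal correctors appear in \cite{BV,CL}. For the duality between positive stresses and monotone maps see \name{Cavalletti}-\name{Westdickenberg} \cite{CW}, and for fine properties of monotone maps see \name{Alberti}-\name{Ambrosio} \cite{AA}. The facts of this kind that we need are proved below.

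\subsection{Outline}

Sect.~\ref{sec:ci} introduces $\sN$ and derives a convex integration theorem from a lemma about one droplet. That lemma is proved in Sect.~\ref{sec:droplet}. Sect.~\ref{sec:main} contains the proofs of Thms.~\ref{thm:wild}, \ref{thm:compact} and \ref{thm:exist}. From now on $1\le\gamma<\frac{21}{20}$.

\section{Convex Integration in the Energy Class}\label{sec:ci}

\subsection{Preliminaries}

The \emph{residual} of a smooth flow is
$$
\sR[\rho,u]:=\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla p(\rho)-\Div\mS(\nabla u).
$$
It has zero spatial mean, since the total momentum is constant.

Let $\psi(x)=c\exp(-1/(1-|x|^2))$ for $|x|<1$ and $\psi(x)=0$ otherwise, with $\int_{\R^3}\psi=1$. We write $\psi_r(x)=r^{-3}\psi(x/r)$ and use the same symbol for its periodization. A \emph{bump} is a function $\chi(t)=c_1\exp(-1/(1-c_2^2(t-c_3)^2))$ with $c_1,c_2>0$, extended by zero where $c_2|t-c_3|\ge1$. For all $k\ge0$ and $\vartheta\in(0,1)$ we have
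\begin{equation}\label{eq:flat}
|\nabla^k\psi|\le C_{k,\vartheta}\,\psi^{1-\vartheta},\qquad |\chi^{(k)}|\le C_{\chi,k,\vartheta}\,\chi^{1-\vartheta}.
\end{equation}
Matrices carry the Frobenius norm.

\subsection{Geometric Setup: The Test Class $\sT$ and the Functional $\sN$}

\begin{defn}
We set
$$
\sT:=\Big\{\varphi\in C^\infty(\T^3;\R^3)\,\Big|\,D\varphi\le\id,\ \int\varphi\dd x=0\Big\},\qquad \sN(f):=\sup_{\varphi\in\sT}\int f\cdot\varphi\dd x .
$$
\end{defn}

The functional $\sN$ is non-negative, subadditive and positively homogeneous, but it is not even. For $\varphi\in\sT$, regarded as a periodic map on $\R^3$, we define
$$
h_\varphi(x,r):=\frac1{r^2}\int_{B_r(x)}(3-\Div\varphi)\dd y .
$$
The integrand is non-negative.

\begin{lemma}\label{lemma:T}
Let $\varphi\in\sT$.
\begin{enumerate}
\item The map $r\mapsto h_\varphi(x,r)$ is non-decreasing.
\item It holds that $|(\varphi*\psi_r)(x)-\varphi(x)|\le h_\varphi(x,r)$.
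\item We have $\|\varphi\|_{L^\infty}+\|D\varphi\|_{L^1}\le C$ with an absolute constant, and $\sT$ is precompact in $L^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b) take $x=0$ and put $G(y)=y-\varphi(y)+\varphi(0)$. Then $G(0)=0$ and $DG\ge0$. So $r\mapsto G(rn)\cdot n$ is non-negative and non-decreasing for each unit vector $n$. Since
$$
h_\varphi(0,r)=\int_{S^2}G(rn)\cdot n\dd S(n),
$$
we obtain (a). Next,
$$
\int_{B_r}G\dd y=\int_{\partial B_r}y\,(G\cdot n)\dd S-\int_{B_r}y\Div G\dd y .
$$
As $G\cdot n\ge0$ and $\Div G\ge0$, each term on the right has norm at most $r^3h_\varphi(0,r)$. Hence the mean of $\varphi$ over $B_r$ differs from $\varphi(0)$ by at most $\frac3{2\pi}h_\varphi(0,r)$. The kernel $\psi_r$ is an average of normalized indicator functions of balls $B_{r'}$ with $r'\le r$. So (b) follows from (a).

The matrix $\id-D\varphi$ is positive semi-definite and its trace has integral $3$. This bounds $\|D\varphi\|_{L^1}$ and $h_\varphi(x,2)$. The periodization of $\psi_2$ is bounded below by some $c>0$, and $\varphi$ has zero mean. Thus $\|\varphi*\psi_2\|_{L^\infty}\le(1-c)\|\varphi\|_{L^\infty}$, and (b) with $r=2$ bounds $\|\varphi\|_{L^\infty}$. Finally, integrating (b) gives $\|\varphi*\psi_r-\varphi\|_{L^1}\le4\pi r$, while $\{\varphi*\psi_r\,|\,\varphi\in\sT\}$ is bounded in $C^1$ for fixed $r$. This proves precompactness.
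\end{proof}

Consequently, for vector fields $f$ and symmetric matrix fields $A$, $Q$ we have
\begin{equation}\label{eq:N}
\sN(f)\le C\|f\|_{L^1},\qquad \sN(\Div A)\le C\|A\|_{L^\infty},\qquad \sN(-\Div Q)\le\int\tr Q\dd x\quad\text{if }Q\ge0.
\end{equation}
The last inequality has the following converse.

\begin{lemma}\label{lemma:dual}
Let $f$ be smooth with zero mean, let $\sN(f)<c$ and $\ep>0$. Then there is a finite sum $R=\sum_ib_i\,\xi_i\otimes\xi_i$, with smooth functions $b_i>0$ and constant unit vectors $\xi_i$, such that
$$
\sN(f+\Div R)\le\ep,\qquad \Big|\int\tr R\dd x-c\Big|\le\ep .
$$
\end{lemma}

\begin{proof}
For a continuous symmetric matrix field $A$, let $\Lambda(A)$ be the least number $a\ge0$ with $A\le a\id$ on $\T^3$. The functional $\Lambda$ is sublinear. The linear functional $D\varphi\mapsto\int f\cdot\varphi$ is well defined for smooth $\varphi$ and is dominated by $\sN(f)\Lambda$. By the theorems of Hahn--Banach and Riesz, it extends to a symmetric matrix-valued measure $R_0$ with $\int A:{\rm d}R_0\le\sN(f)\Lambda(A)$ for all $A$. Taking $A\le0$ and $A=\id$, we find
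$$
R_0\ge0,\qquad \tr R_0(\T^3)\le\sN(f),\qquad \Div R_0=-f .
$$
Let $R_1=R_0*\psi_r+a\id$, with $a>0$ chosen so that $\int\tr R_1=c$. Then $f+\Div R_1=f-f*\psi_r$, which is small in $L^1$ for small $r$.

Using a fine partition of unity and diagonalizing finitely many values of $R_1$, we approximate $R_1$ uniformly by a sum $\sum_ib_i\,\xi_i\otimes\xi_i$ with smooth $b_i\ge0$. We add a small constant to each $b_i$ and conclude by \eqref{eq:N}.
\end{proof}

\subsection{Functional Setup}

\subsubsection{Subsolutions and the Convex Integration Theorem}

Fix a bounded continuous \emph{energy profile} $e:[0,\infty)\to\R$. For $\tau\in\{-1\}\cup[0,\infty]$ put $I_\tau:=[0,\infty)\cap(\tau,\infty)$. The \emph{gap} of $(\rho,u)\in\sX$ is the continuous function $g:=e-H[\rho,u]$.

\begin{defn}\label{defn:sub}
A pair $(\rho,u)\in\sX$ is a \emph{$\tau$-subsolution} if the following holds.
\begin{enumerate}
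\item It satisfies Defn.~\ref{defn:weak}\,(a) with $\rho_0=\rho(0)$, and its total momentum is constant.
\item For every finite $t$ with $0\le t\le\tau$ we have $g(t)=0$ and, for all $\varphi\in C^\infty(\T^3;\R^3)$,
\begin{equation}\label{eq:weakmom}
\int\big((\rho u)(t)-(\rho u)(0)\big)\cdot\varphi\dd x=\int_0^t\!\!\int\big(\rho u\otimes u+p(\rho)\id-\mS(\nabla u)\big):\nabla\varphi\dd x\dd t'.
\end{equation}
\item It is a smooth flow on $I_\tau$, and
\begin{equation}\label{eq:strict}
\inf_{t\ge t_1}\Big(2g(t)-\sN\big(\sR[\rho,u](t)\big)\Big)>0\qquad\text{for every }t_1\in I_\tau .
\end{equation}
\end{enumerate}
\end{defn}

For $\tau=-1$ condition (b) is void. An $\infty$-subsolution is a weak solution with $H=e$.

\begin{thm}\label{thm:ci}
Let $(\ov\rho,\ov u)$ be a $\tau$-subsolution, let $\tau'\in[0,\infty]$ with $\tau'>\tau$, and let $\ep>0$. Then there is a $\tau'$-subsolution $(\rho,u)$ which equals $(\ov\rho,\ov u)$ for $0\le t\le\tau$ and satisfies $d\big((\rho,u),(\ov\rho,\ov u)\big)\le\ep$. If $\tau'=\infty$, there are infinitely many such pairs.
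\end{thm}

\subsubsection{Perturbation Property and Proof of Thm.~\ref{thm:ci}}

One step of the iteration removes a prescribed fraction of both the gap and the residual.

\begin{prop}[Perturbation Property]\label{prop:pert}
Let $(\rho,u)$ be a $\tau$-subsolution with gap $g$. Let $\kappa:[0,\infty)\to[0,1)$ be continuous with compact support in $I_\tau$, let $U$ be a neighbourhood of $\supp\kappa$, and let $\ep>0$. Then there is a $\tau$-subsolution $(\rho',u')$ with gap $g'$ which equals $(\rho,u)$ outside a compact subset of $U\cap I_\tau$, and such that for all $t\ge0$
\begin{align}
d\big((\rho',u'),(\rho,u)\big)&\le\ep, \label{eq:p1}\\
|g'-(1-\kappa)g|&\le\ep, \label{eq:p2}\\
\|\rho'u'\otimes u'-\rho u\otimes u\|_{L^1}&\le2\kappa g+\ep. \label{eq:p3}
\end{align}
\end{prop}

We postpone the proof to Sect.~\ref{subsec:pert}.

\begin{proof}[Proof of Thm.~\ref{thm:ci}]
Put $T_k=\tau'$ if $\tau'<\infty$, and $T_k=k$ otherwise. Starting from $(\ov\rho,\ov u)$, we define $\tau$-subsolutions $(\rho_k,u_k)$, $k\ge0$, with gaps $g_k\ge0$ and residuals $\sR_k$.

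Let $\zeta_k:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,T_k]$ and equal to $0$ beyond $T_k+2^{-k}$. Set
$$
\kappa_k=\zeta_k\,\big(1-2^{-k}/g_k\big)_+\quad\text{on }I_\tau,\qquad\kappa_k=0\quad\text{elsewhere}.
$$
If $\tau\ge0$, then $g_k(\tau)=0$. So in all cases $\kappa_k$ has compact support in $I_\tau$. Prop.~\ref{prop:pert} with $\kappa=\kappa_k$, $U=\{t<T_k+2^{1-k}\}$ and error $\ep_k\le2^{-k-1}\min\{\ep,1\}$ yields $(\rho_{k+1},u_{k+1})$. If $\tau'<\infty$, we also require
\begin{equation}\label{eq:margin}
\ep_k\le2^{-k-3}\min_{i\le k}\mathfrak m_i,\qquad\text{where}\quad \mathfrak m_i:=\inf_{t\ge\tau'}\big(2g_i-\sN(\sR_i)\big)>0 .
\end{equation}

By \eqref{eq:p1} the sequence converges with respect to $d$ to a pair $(\rho,u)$ within distance $\ep$ of $(\ov\rho,\ov u)$. By \eqref{eq:p2},
\begin{equation}\label{eq:gap}
g_{k+1}\le2^{1-k}\ \text{ on }[0,T_k],\qquad g_{k+1}\le g_k+\ep_k\ \text{ everywhere}.
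\end{equation}
Also $\kappa_kg_k\le g_k-g_{k+1}+\ep_k$. Summing \eqref{eq:p3}, we get for $l>k$
\begin{equation}\label{eq:cauchy}
\|\rho_lu_l\otimes u_l-\rho_ku_k\otimes u_k\|_{L^1}\le2g_k+3\cdot2^{-k}.
\end{equation}
If $\tau'=\infty$, the right-hand side tends to zero locally uniformly in $t$. If $\tau'<\infty$, the left-hand side vanishes for $t\ge\tau'+2^{1-k}$. In that case \eqref{eq:gap} and the continuity of $g_i$ show, for each $i\ge1$, that
$$
\limsup_{k\to\infty}\ \sup_{[0,\tau'+2^{1-k}]}g_k\ \le\ \sup_{[0,\tau']}g_i+2^{-i}\ \le\ 2^{3-i}.
$$
In both cases $\rho_ku_k\otimes u_k$ therefore converges in $L^1$, locally uniformly in time. At each time the limit is $\rho u\otimes u$, as one sees by passing to an a.e.\ convergent subsequence. Hence $(\rho,u)\in\sX$, and $g_k$ converges locally uniformly to its gap $g$.

We now check Defn.~\ref{defn:sub} with $\tau'$ in place of $\tau$. Condition (a) is stable under convergence with respect to $d$.

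By \eqref{eq:gap} we have $g(t)=0$ for $t\le\tau'$. Since $\sR_k$ has zero mean, \eqref{eq:strict} gives
$$
\Big|\int\sR_k\cdot\varphi\dd x\Big|\le2g_k\|D\varphi\|_{L^\infty}\qquad\text{on }I_\tau
$$
for every smooth $\varphi$. Thus $(\rho_k,u_k)$ satisfies \eqref{eq:weakmom} up to an error of at most $2\|D\varphi\|_{L^\infty}\int_0^tg_k$. This error tends to zero for $t\le\tau'$, which proves (b).

For (c) let $\tau'<t_1<\infty$, and choose $k$ with $\tau'+2^{1-k}<t_1$. Then $(\rho,u)=(\rho_k,u_k)$ on a neighbourhood of $[t_1,\infty)$, and $|g-g_k|\le\sum_{i\ge k}\ep_i\le\mathfrak m_k/4$ there by \eqref{eq:margin}. So the infimum in \eqref{eq:strict} is at least $\mathfrak m_k/2$.

Finally let $\tau'=\infty$. Letting $\ep\to0$ produces $\infty$-subsolutions which converge to $(\ov\rho,\ov u)$. None of them equals $(\ov\rho,\ov u)$, whose gap is positive on $I_\tau$. Hence infinitely many of them are distinct.
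\end{proof}

\subsection{Proof of the Perturbation Property}\label{subsec:pert}

The proof consists in adding finitely many droplets, one after another.

\begin{lemma}[One droplet]\label{lemma:drop}
Let $\chi$ be a bump and let $J\supset\supp\chi$ be a bounded open interval. Let $(\rho,u)$ be a smooth flow on $K=\ov J\cap[0,\infty)$. Let $b\in C^\infty(\T^3)$ be positive, $\xi$ a unit vector and $\ep>0$. Then there is a smooth flow $(\rho',u')$ on $K$ with the same total momentum, equal to $(\rho,u)$ outside a compact subset of $J$, such that for all $t\in K$
\begin{align}
\|\rho'-\rho\|_{L^{4/3}}+\|u'-u\|_{H^1}&\le\ep, \label{eq:d1}\\
\Big|\int\big(\rho'|u'|^2-\rho|u|^2-\chi^2b\big)\dd x\Big|&\le\ep, \label{eq:d2}\\
\|\rho'u'\otimes u'-\rho u\otimes u\|_{L^1}&\le\chi^2\int b\dd x+\ep, \label{eq:d3}\\
\sN\Big(\sR[\rho',u']-\sR[\rho,u]-\chi^2\Div(b\,\xi\otimes\xi)\Big)&\le\ep. \label{eq:d4}
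\end{align}
\end{lemma}

This lemma is proved in Sect.~\ref{sec:droplet}.

\begin{proof}[Proof of Prop.~\ref{prop:pert}]
We may assume $\kappa\not\equiv0$. Write $\sR=\sR[\rho,u]$. Fix a compact set $K_0\subset U\cap I_\tau$ which is a neighbourhood of $\supp\kappa$ in $[0,\infty)$, and let $\ep'\in(0,1)$. Constants $C$ in this proof do not depend on $\ep'$.

Extend $\kappa$ continuously to negative times, mollify it with a normalized squared bump, and pass to a Riemann sum. This gives finitely many bumps $\chi_l$ with $|\sum_l\chi_l^2-\kappa|\le\ep'$ on $[0,\infty)$. Their supports can be taken arbitrarily short and close to $\supp\kappa$. Pick $t_l\in\supp\chi_l\cap[0,\infty)$. We may assume
$$
\|\sR(t)-\sR(t_l)\|_{L^1}+|g(t)-g(t_l)|\le\ep'\qquad\text{for }t\in\supp\chi_l\cap[0,\infty).
$$
By \eqref{eq:strict}, Lemma~\ref{lemma:dual} applies with $f=\sR(t_l)$, $c=2g(t_l)$ and error $\ep'$. Call the resulting field $R_l$ and set $R(t,x)=\sum_l\chi_l^2(t)R_l(x)$. Subadditivity of $\sN$ and \eqref{eq:N} give
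$$
\sN(\kappa\sR+\Div R)\le C\ep',\qquad\Big|\int\tr R\dd x-2\kappa g\Big|\le C\ep'\qquad\text{on }I_\tau .
$$

The field $R$ is a finite sum of terms $\chi^2b\,\xi\otimes\xi$. Apply Lemma~\ref{lemma:drop} to each term in turn, always starting from the flow obtained last and changing it only at times in $K_0$. The sum of the errors can be made as small as we like. In particular, by \eqref{eq:d1}, we can arrange that $\int P(\rho)\dd x$ and $\int_0^t\sD(u)$ change by at most $\ep'$, uniformly in $t\ge0$.

The final pair $(\rho',u')$ then satisfies \eqref{eq:p1}--\eqref{eq:p3} with $C\ep'$ in place of $\ep$. Its residual is
$$
\sR'=(1-\kappa)\sR+(\kappa\sR+\Div R)+(\sR'-\sR-\Div R),
$$
so \eqref{eq:d4} gives $\sN(\sR')\le(1-\kappa)\sN(\sR)+C\ep'$. Nothing has changed for $t<t_*:=\min K_0$, and for $t\ge t_*$ we have
$$
2g'-\sN(\sR')\ \ge\ (1-\max\kappa)\inf_{t\ge t_*}\big(2g-\sN(\sR)\big)-C\ep'.
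$$
This is positive for small $\ep'$. Hence $(\rho',u')$ is a $\tau$-subsolution.
\end{proof}

\section{Construction of One Droplet}\label{sec:droplet}

We now prove Lemma~\ref{lemma:drop}. The construction depends on a large integer $\lambda$. All estimates are uniform in time, and $o(1)$ refers to $\lambda\to\infty$. We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $\lambda$. We write $A\lessapprox B$ if $A\lesssim\lambda^\vartheta B$ for every $\vartheta>0$. The norms $C^k$ involve spatial derivatives only.

\subsection{Step 1: The Path}

Put $a=b/\int b$. By Moser's theorem \cite{Moser}, every smooth positive probability density on $\T^3$ is the image of Lebesgue measure under a smooth diffeomorphism. Let $Y$ be such a diffeomorphism for $a$.

Let $\Gamma:\R/\Z\to\R^3$ be a smooth loop with constant speed $\ell>0$, and set
$$
M_0=\frac1{\ell^2}\int b\dd x,\qquad R_\Gamma(x)=\int_0^1\Gamma'(\theta)\otimes\Gamma'(\theta)\,a(x-\Gamma(\theta))\dd\theta .
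$$
We take for $\Gamma$ a small and thin ellipse, centred at $0$, with major axis parallel to $\xi$. Then $M_0R_\Gamma$ is uniformly close to $b\,\xi\otimes\xi$. By \eqref{eq:N} we can fix $\Gamma$ such that
\begin{equation}\label{eq:loop}
\sN\big(\chi^2\Div(M_0R_\Gamma-b\,\xi\otimes\xi)\big)\le\ep/2 .
\end{equation}

The droplet will run around this loop while the centre of the loop drifts through the torus. Its path is
$$
Z(\theta)=\Gamma(\theta)+Y(\alpha(\theta))\in\T^3,\qquad \alpha(\theta)=\Big(\frac\theta\lambda,\frac\theta{\lambda^2},\frac\theta{\lambda^3}\Big).
$$
The path has period $\lambda^3$, and $Z'=\Gamma'+O(\lambda^{-1})$, $Z''=\Gamma''+O(\lambda^{-2})$. We denote the mean over one period by $\langle\cdot\rangle$. With $s=\lambda^{-1}$ we define
$$
f_1(\theta,x)=Z''(\theta)\,\psi_s(x-Z(\theta)),\qquad f_2(\theta,x)=s\,\nabla\psi_{2s}(x-Z(\theta)).
$$

\begin{lemma}\label{lemma:path}
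Uniformly in $x$, and for each $k\ge0$, we have
$$
\langle\psi_{2s}(x-Z)\rangle\lesssim1,\qquad \langle|\nabla^kf_1|\rangle+\langle|\nabla^kf_2|\rangle\lesssim\lambda^k .
$$
Moreover $\sN(\langle f_1\rangle-\Div R_\Gamma)=o(1)$.
\end{lemma}

\begin{proof}
Write $\theta\in[0,\lambda^3)$ as $\theta=\theta_0+n_1+\lambda n_2+\lambda^2n_3$ with $\theta_0\in[0,1)$ and $n=(n_1,n_2,n_3)\in\{0,\dots,\lambda-1\}^3$. Then $\alpha(\theta)=n/\lambda+O(\lambda^{-1})$ in $\T^3$, so
\begin{equation}\label{eq:grid}
Z(\theta)=\Gamma(\theta_0)+Y(n/\lambda)+O(\lambda^{-1}).
\end{equation}
Fix $x$ and $\theta_0$. Since $Y^{-1}$ is Lipschitz, only boundedly many $n$ satisfy $|Z(\theta)-x|\le2s$. So $Z$ spends a fraction $\lesssim\lambda^{-3}$ of its period in $B_{2s}(x)$. The first claims follow, because $\psi_{2s}\lesssim\lambda^3$ and $|\nabla^kf_i|\lesssim\lambda^{3+k}$.

For fixed smooth $\varphi$, \eqref{eq:grid} and convergence of Riemann sums yield
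$$
\int\langle f_1\rangle\cdot\varphi\dd x=\big\langle Z''\cdot(\varphi*\psi_s)(Z)\big\rangle\ \longrightarrow\ \int_0^1\!\!\int\Gamma''(\theta)\cdot\varphi(\Gamma(\theta)+y)\,a(y)\dd y\dd\theta .
$$
Integrating by parts in $\theta$, we see that the limit equals $-\int R_\Gamma:\nabla\varphi$. As $\langle f_1\rangle$ is bounded in $L^\infty$, it converges weakly-$*$ to $\Div R_\Gamma$. The convergence is uniform on $\sT$, which is precompact in $L^1$ by Lemma~\ref{lemma:T}\,(c).
\end{proof}

For $i=1,2$ let $G_i(\theta,x)$ be the $\lambda^3$-periodic solution of
$$
\partial_\theta^2G_i=f_i-\langle f_i\rangle,\qquad\langle G_i\rangle=0 .
$$
Integrating over a period and using Lemma~\ref{lemma:path}, we find
\begin{equation}\label{eq:G}
|\nabla^k\partial_\theta G_i|\lesssim\lambda^{3+k},\qquad|\nabla^kG_i|\lesssim\lambda^{6+k}.
\end{equation}

\subsection{Step 2: The Droplet and the Corrector}

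\subsubsection{The Droplet}

Let $\delta=\frac{21-20\gamma}{10}\in(0,\frac1{10}]$. We choose the mass, the speed, the radius and the position as
$$
M=M_0\lambda^{-10},\qquad\omega(t)=\lambda^{1/2}+\lambda^5\chi(t),\qquad r(t)=\lambda^{-\delta}\omega(t)^{-2},\qquad X(t)=Z(\theta(t)),
$$
where $\theta(t)=\int_0^t\omega$. Then $\lambda^{-10-\delta}\lesssim r\le s$. By \eqref{eq:flat},
\begin{equation}\label{eq:slow}
|\dot\omega|+|\ddot\omega|\lessapprox\omega,\qquad|\dot r|+|\ddot r|\lessapprox r .
\end{equation}
The density of the droplet and its velocity on $B_r(X)$ are
$$
\rho_d=M\psi_r(x-X),\qquad u_d=\dot X+\frac{\dot r}r(x-X).
$$
Its particles move along the curves $X(t)+r(t)y$ with $|y|<1$. Hence $\partial_t\rho_d+\Div(\rho_du_d)=0$, and
\begin{equation}\label{eq:accel}
\partial_t(\rho_du_d)+\Div(\rho_du_d\otimes u_d)=\rho_d\Big(\ddot X+\frac{\ddot r}r(x-X)\Big)=M\omega^2Z''\psi_r(x-X)+o_{L^1}(1).
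\end{equation}
Here we used $\ddot X=\omega^2Z''+\dot\omega Z'$ and $M(|\dot\omega|+|\ddot r|)\lessapprox\lambda^{-5}$. Functions of $\theta$ are evaluated at $\theta(t)$ from now on.

\subsubsection{The Corrector}

Let $C_*$ be a constant, independent of $\lambda$, which will be fixed in Lemma~\ref{lemma:confine}. Set
$$
F=M^\gamma r^{2-3\gamma},\qquad A_1=M\omega^2,\qquad A_2=C_*(A_1+F),\qquad\beta_i=A_i/\omega^2 .
$$
We have $F/\omega^2=M^\gamma\lambda^{\delta(3\gamma-2)}\omega^{6\gamma-6}\lesssim\lambda^{20\gamma-30+2\delta}=\lambda^{-9-8\delta}$. Together with \eqref{eq:slow} this gives
\begin{equation}\label{eq:beta}
\beta_i+|\dot\beta_i|+|\ddot\beta_i|\lessapprox\lambda^{-9-8\delta},\qquad A_2s=o(1),\qquad A_1=M_0\chi^2+o(1).
\end{equation}
We define
$$
W=\beta_1G_1+\beta_2G_2,\qquad\sigma=\Div W-M,\qquad j=-\partial_tW-M\omega\langle Z'\rangle .
$$
Then $\partial_t\sigma+\Div j=0$. Since $\int f_1\dd x=Z''$ and $\int f_2\dd x=0$, we have $\partial_\theta\int G_1\dd x=Z'-\langle Z'\rangle$ and $\int G_2\dd x=0$. As $\beta_1=M$ is constant, it follows that
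\begin{equation}\label{eq:means}
\int(\rho_d+\sigma)\dd x=0,\qquad\int(\rho_du_d+j)\dd x=0 .
\end{equation}
From \eqref{eq:G} and \eqref{eq:beta} we obtain
\begin{equation}\label{eq:corr}
\|\sigma\|_{C^2}\lessapprox\lambda^{-8\delta},\qquad\|j\|_{C^1}\lessapprox\lambda^{-8\delta},\qquad\|j\|_{C^2}\lesssim\lambda .
\end{equation}
Furthermore
$$
\partial_t^2(\beta_iG_i)=A_i\big(f_i-\langle f_i\rangle\big)+(2\dot\beta_i\omega+\beta_i\dot\omega)\,\partial_\theta G_i+\ddot\beta_iG_i ,
$$
and the last two terms are $\lesssim\lambda^{-1}$. Therefore
\begin{equation}\label{eq:jt}
\partial_tj=-\sum_{i=1}^2A_i\big(f_i-\langle f_i\rangle\big)+o_{L^\infty}(1).
\end{equation}

\subsubsection{The New Flow}

Choose $\zeta\in C_c^\infty(J;[0,1])$ with $\zeta=1$ on an open interval $J_0\supset\supp\chi$. Put $\widetilde\rho=\rho_d+\sigma$ and $\widetilde m=\rho_du_d+j$, and define
$$
\rho'=\rho+\zeta\widetilde\rho,\qquad\rho'u'=\rho u+\zeta\widetilde m-\dot\zeta\,\nabla\Delta^{-1}\widetilde\rho .
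$$
By \eqref{eq:corr}, $\rho'\ge\frac12\min\rho$ for large $\lambda$. Using \eqref{eq:means}, we see that $(\rho',u')$ is a smooth flow with the same total momentum as $(\rho,u)$.

We first dispose of the times $t\notin J_0$. There $\chi$ vanishes locally, so $\omega=\lambda^{1/2}$, $r=\lambda^{-1-\delta}$ and the $\beta_i$ are locally constant. Hence
\begin{align*}
\|\rho_d\|_{C^2}+\|\rho_du_d\|_{C^2}+\|\partial_t(\rho_du_d)\|_{C^0}&\lesssim M\omega r^{-5}+M\omega^2r^{-4}=o(1),\\
\|j\|_{C^2}+\|\partial_tj\|_{C^0}&\lesssim\lambda^{-9}\big(\omega\lambda^5+\omega^2\lambda^3\big)=o(1).
\end{align*}
Also $\|\sigma\|_{C^2}=o(1)$ and $\partial_t\widetilde\rho=-\Div\widetilde m$, and the operator $\nabla\Delta^{-1}$ has an integrable kernel. It follows that $\rho'-\rho$ and $u'-u$ are $o(1)$ in $C^2$, and that $\partial_t(\rho'u'-\rho u)$ is $o(1)$ in $C^0$. So \eqref{eq:d1}--\eqref{eq:d4} hold at these times if $\lambda$ is large.

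In the remaining steps $t\in J_0\cap K$. The new flow is then the superposition of the droplet and an ambient flow:
$$
\rho'=\rho_a+\rho_d,\qquad\rho'u'=\rho_au_a+\rho_du_d,\qquad\text{where}\quad\rho_a=\rho+\sigma,\quad\rho_au_a=\rho u+j .
$$
By \eqref{eq:corr},
\begin{equation}\label{eq:amb}
\|\rho_a-\rho\|_{C^2}+\|u_a-u\|_{C^1}=o(1),\qquad\|u_a\|_{C^2}\lesssim\lambda\le r^{-1}.
\end{equation}

\subsection{Step 3: Interaction Terms and Energy}

Direct computation gives
\begin{align}
u'&=u_a+w, & w&:=\frac{\rho_d}{\rho'}(u_d-u_a), \notag\\
\rho'u'\otimes u'&=\rho_au_a\otimes u_a+\rho_du_d\otimes u_d-Q, & Q&:=\frac{\rho_a\rho_d}{\rho'}(u_d-u_a)\otimes(u_d-u_a), \label{eq:split}\\
p(\rho')&=p(\rho_a)+p(\rho_d)+q, \notag
\end{align}
where the last line defines $q$. The terms $w$, $Q$ and $q$ vanish outside $B_r(X)$, and $Q\ge0$.

\begin{lemma}\label{lemma:inter}
We have $\|w\|_{H^1}+\|\nabla^2w\|_{L^1}+\|Q\|_{L^1}+\|\nabla q\|_{L^1}=o(1)$.
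\end{lemma}

\begin{proof}
Put $A=Mr^{-3}\lesssim\lambda^{21}$. By \eqref{eq:flat}, for $k=1,2$ and every $\vartheta\in(0,1)$,
$$
|\nabla^k\rho_d|\lesssim r^{-k}A^\vartheta\rho_d^{1-\vartheta}.
$$
As $\rho_a$ is bounded below, this implies $|\nabla^k\rho_d|\lessapprox r^{-k}\rho'$. With \eqref{eq:amb} we infer $|\nabla^k(\rho_d/\rho')|\lessapprox r^{-k}$. On $B_r(X)$ we also have
$$
|u_d-u_a|\lesssim\omega,\qquad|\nabla(u_d-u_a)|\lessapprox1,\qquad|\nabla^2(u_d-u_a)|\lesssim r^{-1}.
$$
Thus $|\nabla^kw|\lessapprox\omega r^{-k}$ for $k\le2$, and $|Q|\lesssim\omega^2$. Consequently
$$
\|w\|_{H^1}^2\lessapprox\omega^2r=\lambda^{-\delta},\qquad\|\nabla^2w\|_{L^1}\lessapprox\omega r\le\lambda^{-1/2},\qquad\|Q\|_{L^1}\lesssim\omega^2r^3\le\lambda^{-2}.
$$

For the pressure term we write, on $B_r(X)$,
$$
\nabla q=\gamma\big((\rho')^{\gamma-1}-\rho_a^{\gamma-1}\big)\nabla\rho_a+\gamma\big((\rho')^{\gamma-1}-\rho_d^{\gamma-1}\big)\nabla\rho_d .
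$$
Since $z^{\gamma-1}\ge z$ for $z\in(0,1]$, the second bracket lies between $0$ and $(\rho')^{\gamma-2}\rho_a$. Hence $|\nabla q|\lessapprox r^{-1}(1+A)^{\gamma-1}$, and
$$
\|\nabla q\|_{L^1}\lessapprox r^2+M^{\gamma-1}r^{5-3\gamma}\lesssim\lambda^{-1}.
$$
This proves the lemma.
\end{proof}

We have $\|\rho_d\|_{L^{4/3}}\lesssim Mr^{-3/4}=o(1)$. Together with \eqref{eq:amb} and Lemma~\ref{lemma:inter}, this gives \eqref{eq:d1} for large $\lambda$. Because $\Gamma$ has constant speed,
$$
\int\rho_d|u_d|^2\dd x=M\omega^2|Z'|^2+O(M\dot r^2)=M_0\ell^2\chi^2+o(1)=\chi^2\int b\dd x+o(1).
$$
Now \eqref{eq:d2} and \eqref{eq:d3} follow from \eqref{eq:split}.

\subsection{Step 4: Confinement}

The pressure force $\nabla p(\rho_d)$ has $L^1$ norm of order $F$, which is large. The next lemma shows that the term $-A_2f_2$ in \eqref{eq:jt} compensates for it. The same term lets us replace $\psi_r$ by $\psi_s$ in \eqref{eq:accel}.

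\begin{lemma}\label{lemma:confine}
If $C_*$ is large enough, independently of $\lambda$, then
$$
\Phi:=A_1Z''\,(\psi_r-\psi_s)(x-X)+\nabla p(\rho_d)-A_2f_2
$$
satisfies $\sN(\Phi)\le3A_2s=o(1)$.
\end{lemma}

\begin{proof}
Let $\varphi\in\sT$ and put $h=h_\varphi(X,s)$. Since $r\le s$, Lemma~\ref{lemma:T}\,(a) and (b) give
$$
\int A_1Z''(\psi_r-\psi_s)(x-X)\cdot\varphi\dd x\le2A_1|Z''|\,h .
$$
The function $p(\rho_d)\ge0$ is supported in $\ov{B_r(X)}$ and bounded by $CM^\gamma r^{-3\gamma}=CFr^{-2}$. Using Lemma~\ref{lemma:T}\,(a) again,
$$
\int\nabla p(\rho_d)\cdot\varphi\dd x\le\int p(\rho_d)(3-\Div\varphi)\dd x\le CF\,h_\varphi(X,r)\le CFh .
$$
Finally, $\psi_{2s}\ge cs^{-3}$ on $B_s$ with an absolute constant $c>0$, and $3-\Div\varphi\ge0$. Therefore
$$
\int f_2\cdot\varphi\dd x=s\int\psi_{2s}(x-X)(3-\Div\varphi)\dd x-3s\ \ge\ ch-3s .
$$
Altogether,
$$
\int\Phi\cdot\varphi\dd x\le\Big(2|Z''|A_1+CF-cC_*(A_1+F)\Big)h+3A_2s .
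$$
Since $|Z''|\lesssim1$, the bracket is non-positive for large $C_*$. The claim follows from \eqref{eq:beta}.
\end{proof}

\subsection{Step 5: Conclusion}

It remains to prove \eqref{eq:d4}. The symmetric matrix field
$$
\Sigma:=\rho_au_a\otimes u_a-\rho u\otimes u+\big(p(\rho_a)-p(\rho)\big)\id-\mS\big(\nabla(u_a-u)\big)
$$
is $o(1)$ in $L^\infty$ by \eqref{eq:amb}. Combining \eqref{eq:accel}, \eqref{eq:jt} and the decompositions of Step 3, we obtain
\begin{align*}
\sR[\rho',u']-\sR[\rho,u]={}&A_1\langle f_1\rangle+\Phi+A_2\langle f_2\rangle+\Div\Sigma-\Div Q\\
&+\nabla q-\Div\mS(\nabla w)+o_{L^1}(1).
\end{align*}
Each term after the first has $\sN=o(1)$:
\begin{itemize}
\item For $\Phi$ this is Lemma~\ref{lemma:confine}.
\item The term $A_2\langle f_2\rangle$ is the gradient of $A_2s\,\langle\psi_{2s}(x-Z)\rangle$. This function is $o(1)$ in $L^\infty$ by Lemma~\ref{lemma:path} and \eqref{eq:beta}. So the second bound in \eqref{eq:N} applies, as it does to $\Div\Sigma$.
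\item For $-\Div Q$ we use Lemma~\ref{lemma:inter} and the third bound in \eqref{eq:N}.
\item The second line is $o(1)$ in $L^1$ by Lemma~\ref{lemma:inter}.
\end{itemize}
For the first term, \eqref{eq:beta} and Lemma~\ref{lemma:path} show that
$$
\sN\big(A_1\langle f_1\rangle-\chi^2M_0\Div R_\Gamma\big)=o(1).
$$
In view of \eqref{eq:loop}, the left-hand side of \eqref{eq:d4} is at most $\ep/2+o(1)$. Choosing $\lambda$ large completes the proof of Lemma~\ref{lemma:drop}. \qed

\section{Proofs of the Main Theorems}\label{sec:main}

\subsection{Smooth Flows with Prescribed Initial Data}

\begin{lemma}\label{lemma:steer}
Let $(\rho_0,u_0)$ be smooth with $\rho_0>0$. Then there is a smooth flow $(\ov\rho,\ov u)$ on $[0,\infty)$ with this initial value which is a constant state for $t\ge1$ and satisfies $\sR[\ov\rho,\ov u](0)=0$.
\end{lemma}

\begin{proof}
Put $m_0=\rho_0u_0$, $\rho_*=\int\rho_0$, $m_*=\int m_0$ and
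$$
f=\Div\big(\mS(\nabla u_0)-m_0\otimes u_0-p(\rho_0)\id\big).
$$
Choose $\eta_0,\eta_1,\eta_2\in C_c^\infty([0,1))$ which near $t=0$ are equal to $1$, $t$ and $t^2/2$, respectively. We take $0\le\eta_0\le1$, and $\eta_1,\eta_2$ small in the supremum norm. Define
\begin{align*}
\ov\rho&=\rho_*+\eta_0(\rho_0-\rho_*)-\eta_1\Div m_0-\eta_2\Div f,\\
\ov\rho\,\ov u&=m_*-\dot\eta_0\nabla\Delta^{-1}(\rho_0-\rho_*)+\dot\eta_1(m_0-m_*)+\dot\eta_2f .
\end{align*}
Then $\ov\rho>0$, equation \eqref{eq:mass} holds, and the total momentum is $m_*$. The initial value is $(\rho_0,u_0)$, and $\partial_t(\ov\rho\,\ov u)(0)=f$.
\end{proof}

\subsection{Proof of Thms.~\ref{thm:wild}, \ref{thm:compact} and \ref{thm:exist}}

\begin{proof}[Proof of Thm.~\ref{thm:compact}]
By assumption and \eqref{eq:N}, the functions $H[\ov\rho,\ov u]$ and $\sN(\sR[\ov\rho,\ov u])$ are bounded on $[0,\infty)$. So $(\ov\rho,\ov u)$ is a $(-1)$-subsolution for a sufficiently large constant profile $e$. Thm.~\ref{thm:ci} with $\tau'=\infty$ and $\ep=1/k$ yields weak solutions $(\rho_k,u_k)$ which converge to $(\ov\rho,\ov u)$ and satisfy $H[\rho_k,u_k]\equiv e$. Their initial energy is $e$, and \eqref{eq:energy} holds with equality.

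If $\ov u=0$ and $\ov\rho$ is not constant, then $\nabla p(\ov\rho)\ne0$. So the limit does not solve \eqref{eq:mom}.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:wild}]
Let $(\ov\rho,\ov u)$ be a $(-1)$-subsolution for a constant profile $e$. Thm.~\ref{thm:ci} with $\tau'=0$ gives a $0$-subsolution arbitrarily close to it. A second application, with $\tau=0$ and $\tau'=\infty$, gives infinitely many weak solutions with $H\equiv e$ and with the initial value of that $0$-subsolution. Thus $(\ov\rho(0),\ov u(0))$ is a limit in $L^{4/3}\times H^1$ of wild data of energy $e$.

(a) For large $e$ this argument applies to the flow of Lemma~\ref{lemma:steer}. Hence every smooth datum with positive density is a limit of wild data. Along such a sequence the momenta converge in $L^{12/11}\subset L^{2\gamma/(\gamma+1)}$, since $H^1\subset L^6$. Smooth data with positive density are dense in both of the stated spaces, so (a) follows.

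(b) The global smooth solution has $\sR=0$ and $H\equiv E(\rho_0,u_0)$. It is therefore a $(-1)$-subsolution for $e=E(\rho_0,u_0)+1/k$. We obtain wild data $(\rho_0^k,u_0^k)\to(\rho_0,u_0)$ in $L^{4/3}\times H^1$ whose energies converge to $E(\rho_0,u_0)$. The integrals $\int P(\rho_0^k)$ converge as well, and hence so do the kinetic energies. Thus $\sqrt{\rho_0^k}\,u_0^k\to\sqrt{\rho_0}\,u_0$ in measure, with convergence of the $L^2$ norms. This implies convergence in $L^2$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:exist}]
We may assume $t_0\le1$. Let $(\ov\rho,\ov u)$ be the flow of Lemma~\ref{lemma:steer} and put $E_0=E(\rho_0,u_0)$. The residual vanishes at $t=0$ and for $t\ge1$, and $H[\ov\rho,\ov u]$ is constant for $t\ge1$. So there is $C>0$ with
$$
H[\ov\rho,\ov u](t)+\tfrac12\sN\big(\sR[\ov\rho,\ov u](t)\big)\le E_0+C\min\{t,1\}.
$$
Hence $(\ov\rho,\ov u)$ is a $0$-subsolution for the profile $e(t)=E_0+(C+1)\min\{t/t_0,1\}$. Thm.~\ref{thm:ci} with $\tau'=\infty$ provides infinitely many weak solutions with initial datum $(\rho_0,u_0)$ and $H=e$.
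\end{proof}

\end{document}
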